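\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\widehat T}
\renewcommand{\sec}{\mathbb{S}ec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title{On secant varieties of Segre-Veronese varieties with many factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
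Let $SV^{\pmb n}_{\pmb d}$ be the product $\P^{n_1}\times\dots\times\P^{n_r}$ embedded in multidegree $(d_1,\dots,d_r)$. For $r\geq 80$, with no condition on the dimensions or on the degrees, we compute the dimension of every secant variety of $SV^{\pmb n}_{\pmb d}$. The only defective ones are those in the unbalanced range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\P^{N-1}$ be a non-degenerate variety of dimension $n$. Its \textit{$h$-secant variety} $\sec_h(X)$ is the closure of the set of points lying in the span of $h$ points of $X$. A count of parameters gives
$$
\dim\sec_h(X)\leq\min\{h(n+1),N\}-1,
$$
and $X$ is called \textit{$h$-defective} when the inequality is strict. We study this question for the Segre-Veronese variety $SV^{\pmb n}_{\pmb d}$, the image of $\P^{n_1}\times\dots\times\P^{n_r}$ under $|\cO(d_1,\dots,d_r)|$. Here $n_1\leq\dots\leq n_r$, $n=\sum n_i$ and $N=\prod\binom{n_i+d_i}{n_i}$. The answer determines the rank of a general partially symmetric tensor.

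For $r=1$ the defective cases are listed by the Alexander-Hirschowitz theorem \cite{AH95}. For products of lines they are listed in \cite{CGG11} and \cite{LP13}. There are conjectural lists for Segre varieties \cite{AOP09} and for $r=2$ \cite{AB13}; see \cite{GO22} and \cite{DK25} for progress on the latter. One source of defectivity is present for every $r\geq2$: a factor of degree one whose dimension is very large compared to the rest of the product. These are the \textit{unbalanced} varieties of Catalisano, Geramita and Gimigliano \cite{CGG08}.

For arbitrary $\pmb n$ and $\pmb d$, with $d=\sum d_i\geq 3$, Araujo, Massarenti and Rischter \cite{AMR19} proved non-defectivity for $h$ up to a bound asymptotic to $n_1^{\lfloor\log_2(d-1)\rfloor}$. This was improved in \cite{LMR22}, and then by Taveira Blomenhofer and Casarotti \cite{BC23}, who showed that a defective value of $h$ is within $n+1$ of $N/(n+1)$. Abo, Brambilla, Galuppi and Oneto \cite{ABGO24} closed this gap when $r\geq 3$ and all degrees are at least three, and Ballico \cite{Ba24} closed it when the two largest factors have degree at least three and the others have degree at least two. Much less is known when some degrees equal one. In \cite{ABGO24} it is asked whether, for $r\geq5$, the unbalanced varieties are the only defective ones. We prove that this is so once $r$ exceeds an absolute constant.

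\begin{Theorem}\label{main_intro}
Let $r\geq80$, and let $n_1\leq\dots\leq n_r$ and $d_1,\dots,d_r$ be positive integers. Set $N'=\prod_{i<r}\binom{n_i+d_i}{n_i}$. Then $SV^{\pmb n}_{\pmb d}$ is $h$-defective if and only if
\begin{equation}\label{range}
d_r=1\quad\text{and}\quad N'-(n_1+\dots+n_{r-1})<h<\min\{n_r+1,N'\}.
\end{equation}
In this case $\dim\sec_h(SV^{\pmb n}_{\pmb d})=h(n_r+1+N'-h)-1$.
\end{Theorem}

So for $r\geq 80$ the bounds of \cite{AMR19}, \cite{LMR22} and \cite{BC23} are replaced by the exact answer for every $h$. The defectivity in the range \eqref{range} is known from \cite{CGG08}, and our contribution is the converse. We do not settle the question of \cite{ABGO24} for $5\leq r<80$.

The main difficulty is that one or two factors may be arbitrarily large compared to the others. Then $N/(n+1)$ is at most of the order of $n$, and \cite{BC23} leaves undecided a positive proportion of the values of $h$, possibly all of them. To study $\P^{a-1}\times Y$ in this situation, we project $Y$ from points of $Y$. When the centers of projection are placed on suitable rational curves, the tangent directions normal to a divisor $D\subset Y$ become general vectors, and $Y$ can be replaced by $D$. Repeating this, we arrive at the product of a projective space and an elliptic curve, where the problem is solved by Atiyah's results on semistable bundles \cite{At57}. This proves the theorem when the last factor has degree one and is large. In the remaining cases it leads to non-defectivity for $h\leq N/(n+\frac{13}4)$. We then reach all values of $h$ by a toric degeneration of eight factors, in which single conditions can be moved from one piece to another.

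Several tools come from earlier work. We use the splitting method of \cite{AOP09}, and the stationarity argument of \cite{BC23}, which goes back to \cite{Ad88}. The toric degeneration is a relative form of Draisma's tropical method \cite{Dr08}. A link between Terracini's lemma and tensor products of general bundles on a curve is used by Choe and Hitching in \cite{CH15}.

Section~\ref{tangent} contains some first criteria for the independence of tangent spaces. Section~\ref{inner} deals with projections from general points. In Section~\ref{mainsec} we prove Theorem~\ref{main_intro}, using a result on toric degenerations whose proof occupies Section~\ref{toric}.

\medskip
\noindent{\bf Notation and conventions.}
The ground field is $\C$, varieties are irreducible, and $\P(V)$ is the space of lines in $V$. The linear span of an embedded variety $X$ is $\P(V_X)$, and $N_X=\dim V_X$. We use the same letter for a point and for a vector representing it, and $\T_xX\subset V_X$ is the affine tangent space. Products are taken in their Segre embedding.

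\section{Tangent spaces of Segre-Veronese varieties}\label{tangent}

This section sets up the linear algebra used in the rest of the paper. By Terracini's lemma, $\dim\sec_h(X)+1$ is the dimension of the sum of $h$ general affine tangent spaces. We say that $X$ is \textit{$h$-independent} if this sum is direct. We often use the fact that adding a general point of $X$ to a proper subspace of $V_X$ raises its dimension.

\begin{Notation}\label{notation}
A Segre-Veronese variety with $r$ factors is written $X=F_1\times\dots\times F_r$, where $F_i$ is the Veronese variety $V^{n_i}_{d_i}$ and $n_1\leq\dots\leq n_r$. We have
\begin{equation}\label{size}
N_{F_i}\geq2,\qquad N_{F_i}\geq\frac{(n_i+1)^j}{j!}\ \text{ for } j\leq d_i,\qquad \dim X+1\leq r(n_r+1).
\end{equation}
All the rough estimates below follow from \eqref{size} and from $2^{r-31}\geq r^6$, which holds for $r\geq70$.

Let $k\leq r-40$. Among $F_1,\dots,F_{r-40}$ choose $k$ factors with the smallest values of $N_{F_i}$. We call their product $X_0$ a \textit{light part} of $X$ with $k$ factors. Writing $X=X_0\times X_1$, we have
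\begin{equation}\label{light}
40\dim X_0\leq k\dim X_1,\qquad N_{F_i}\geq N_{X_0}^{1/k}\ \text{ for each factor $F_i$ of $X_1$ with } i\leq r-40.
\end{equation}
\end{Notation}

The next lemma is a variant of the stationarity lemma of \cite{BC23}.

\begin{Lemma}\label{stat}
Let $V$ be an irreducible representation of a group $G$, and $V_0\subset V$ any subspace. Let $E_1,\dots,E_h$ be general members of an irreducible $G$-stable family of $e$-dimensional subspaces of $V$. If
$$
\big(h+\max\{e,\dim V_0\}\big)\,e\leq\dim V,
$$
then the sum $V_0+E_1+\dots+E_h$ is direct. In particular, a Segre-Veronese variety $X$ of dimension $n$ is $h$-independent if $(h+n+1)(n+1)\leq N_X$.
\end{Lemma}

\begin{proof}
For general $E_1,E_2,\dots$ put $S_j=E_1+\dots+E_j$. Suppose that $V_0\cap S_h\neq0$. Then $0\neq V_0\cap S_j=V_0\cap S_{j+1}$ for some $j<h+\dim V_0$. So $V_0\cap S_j$ is unchanged when one $E_i$ is replaced by another general member, and hence it does not depend on the general choice of $E_1,\dots,E_j$. The vectors lying in $S_j$ for a general choice therefore form a non-zero $G$-stable subspace. Thus $S_j=V$, which is impossible since $je<\dim V$. This shows that $V_0\cap S_h=0$. The same argument with $E_i$ in place of $V_0$ gives $E_i\cap S_{i-1}=0$ for $i\leq h$.
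\end{proof}

\begin{Definition}\label{defM}
Let $Y$ be an embedded variety of dimension $y$. Let $a\geq1$ and $h,u,j\geq0$ be integers with $h\leq f:=N_Y-u$, and set $A=\C^a$. Take general points $p_1,\dots,p_f\in Y$, general $\alpha_1,\dots,\alpha_h\in A$, and subspaces $W_1,\dots,W_h\subset V_Y$, each spanned by $j$ general vectors. We say that $M_j(Y;a,h,u)$ holds if
\begin{equation}\label{Sigma}
\Sigma=\sum_{i\leq f}A\otimes p_i+\sum_{i\leq h}\alpha_i\otimes(\T_{p_i}Y+W_i)\subset A\otimes V_Y
\end{equation}
has dimension $af+\min\{h(y+j),au\}$. By semicontinuity it suffices to reach this dimension for one choice of the data.

We write $M$ for $M_0$. Let $U=V_Y/\langle p_1,\dots,p_f\rangle$, a space of dimension $u$. Then $M(Y;a,h,u)$ means that the following map has maximal rank:
$$
\mu_{a,h,u}:\bigoplus_{i\leq h}\T_{p_i}Y/\langle p_i\rangle\longrightarrow A\otimes U,\qquad (v_i)\longmapsto\sum\alpha_i\otimes v_i.
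$$
\end{Definition}

Parts (b) and (c) below are instances of the splitting method of \cite{AOP09}.

\begin{Lemma}\label{basic}
Let $X=\P^{a-1}\times Y$.
\begin{itemize}
\item[(a)] For $h\leq N_Y$, $X$ is not $h$-defective if and only if $M(Y;a,h,N_Y-h)$ holds. If $\mu_{a,h,u}$ is injective, then the spaces $\T_{(\alpha_i,p_i)}X$, $i\leq h$, and $A\otimes p_i$, $h<i\leq f$, are in direct sum.
\item[(b)] If $\mu_{a_1,h_1,u}$ and $\mu_{a_2,h_2,u}$ are both injective, or both surjective, and $h_1+h_2\leq f$, then so is $\mu_{a_1+a_2,h_1+h_2,u}$.
\item[(c)] If $Y$ is $q$-independent, $h\leq aq$ and $qy+h\leq N_Y$, then $X$ is $h$-independent.
\item[(d)] If $Y'$ is the projection of $Y$ from the span of some points of $Y$, and $\dim Y'=y$, then $M(Y';a,h,u)$ implies $M(Y;a,h,u)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (a) follows from $\T_{(\alpha,p)}X=A\otimes p+\alpha\otimes\T_pY$. For (b), write $\C^{a_1+a_2}=\C^{a_1}\oplus\C^{a_2}$ and take $h_1$ of the $\alpha_i$ in the first summand and $h_2$ in the second. In (c), the map $\mu_{1,q',N_Y-h}$ is injective for $q'\leq\min\{q,h\}$, because the other $h-q'$ points are general, and we apply (b). For (d), specialize $N_Y-N_{Y'}$ of the points $p_i$, $i>h$, to a basis of the center of projection.
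\end{proof}

We end this section with an estimate for numbers of points well below $N_Y/(y+1)$.

\begin{Lemma}\label{crude}
Let $Y=Y_0\times Y_1$ be a Segre-Veronese variety of dimension $y$ with $r\geq70$ factors, where $Y_0$ is a light part with $14$ factors. Let $o\in Y_1$ and $V_0=V_{Y_0}\otimes\T_oY_1$. If
$$
q(y+1)\leq\Big(1-\frac1{6r}\Big)N_Y,
$$
then $V_0$ and $q$ general affine tangent spaces of $Y$ are in direct sum.
\end{Lemma}

\begin{proof}
Set $K=N_{Y_0}$, so that $\dim V_0\leq K(y+1)$. If $N_Y\geq6rK(y+1)^2$, then Lemma~\ref{stat} applies. By \eqref{size} this is the case when $d_r\geq2$. So we may assume that $N_Y<6rK(y+1)^2$ and $Y=\P^{c-1}\times Y_0\times Z$, with $c=n_r+1$. Then $q<6r^2Kc$, and $t:=\lceil q/c\rceil+1\leq7r^2K$.

We claim that $Z$ is $t$-independent. Write $Z=F_{r-1}\times Z'$, $c'=n_{r-1}+1$ and $z=\dim Z$, so that $z+1\leq rc'$. Applying \eqref{light} to $14$ factors of $Z'$, we get
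\begin{equation}\label{Zprime}
N_{Z'}\geq2^{r-31}K(n_{r-2}+1)\geq r^5K(\dim Z'+1).
\end{equation}
If $c'<t$, then $(t+z+1)(z+1)\leq14r^4Kc'\leq N_Z$. If $c'\geq t$ and $d_{r-1}\geq2$, then $(t+z+1)(z+1)\leq2r^2c'^2\leq N_Z$. In these two cases the claim follows from Lemma~\ref{stat}. If $c'\geq t$ and $d_{r-1}=1$, it follows from Lemma~\ref{basic}(c) with $q=1$, as $\dim Z'+t\leq N_{Z'}$. Note also that \eqref{Zprime} gives $N_Z\geq r^4K(z+1)\geq6rt(z+1)$.

By homogeneity we may assume that the component $o'\in Z$ of $o$ is general. We have $V_0\subset\C^c\otimes V_0'$, with $V_0'=V_{Y_0}\otimes\T_{o'}Z$. Choose the $q$ points with general components in $Y_0\times Z$, and with components in $\P^{c-1}$ among the basis vectors $e_1,\dots,e_c$, each used at most $t-1$ times. The problem splits along the summands $e_k\otimes V_{Y_0\times Z}$. In each of them we find $V_0'$, at most $t-1$ tangent spaces of $Y_0\times Z$, and at most $q$ further general points. Each of these tangent spaces lies in $V_{Y_0}\otimes\T_{z_i}Z$, for general points $z_i\in Z$. By the claim they form with $V_0'$ a direct sum, of dimension at most $Kt(z+1)\leq KN_Z/(6r)$. Since $c\leq y+1$, we have $q\leq(1-\frac1{6r})KN_Z$. So the sum stays direct when the general points are added.
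\end{proof}

\section{Inner projections}\label{inner}

Our goal in this section is Proposition~\ref{propM}, which establishes $M(Y;a,h,u)$ when $Y$ has many factors and there are enough centers of projection. We first treat a model case.

\begin{Lemma}\label{elliptic}
Let $C\subset\P^{c-1}$ be an elliptic normal curve and $S=\P^{b-1}\times C$. If $h\geq a$ and $bc-u\geq\max\{h,b\}$, then $M_j(S;a,h,u)$ holds for every $j\geq0$.
\end{Lemma}

\begin{proof}
We use the following facts about vector bundles on $C$, from \cite{At57}. Semistable bundles exist in every rank and degree, and their tensor products are semistable. A semistable bundle of degree $\delta\neq0$ has $h^0=\max\{\delta,0\}$, and one of slope greater than $1$ is globally generated. A semistable bundle of degree $0$ is an iterated extension of line bundles of degree $0$.

Let $B=\C^b$, $L=\cO_C(1)$ and $p_i=(\beta_i,z_i)$. Evaluating at the $\alpha_i$ and at the $\beta_i$, define
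$$
\mathcal E=\ker\Big(A^*\otimes\cO_C\to\bigoplus_{i\leq h}\C_{z_i}\Big),\qquad
\mathcal F=\ker\Big(B^*\otimes\cO_C\to\bigoplus_{i\leq f}\C_{z_i}\Big).
$$
These bundles are semistable. As this is an open condition, it is enough to give one example. If $h=a$, take $\mathcal E=\bigoplus\cO_C(-z_i)$. If $h>a$, take a semistable bundle $\mathcal P$ of rank $a$ and degree $h$. It is globally generated, so a general map $\cO_C^a\to\mathcal P$ degenerates along a reduced divisor of degree $h$, and $\mathcal E=\mathcal P^*$ has the required form. The same applies to $\mathcal F$, since $f\geq b$.

Let $j=0$. An element $s\in A^*\otimes B^*\otimes H^0(L)$ annihilates $\Sigma$ if and only if $s(\cdot,\beta_i)$ vanishes at $z_i$ for $i\leq f$, and moreover, for $i\leq h$, $s(\alpha_i,\cdot)$ vanishes at $z_i$ and $s(\alpha_i,\beta_i)$ vanishes twice at $z_i$. These are the local conditions defining $\mathcal E\otimes\mathcal F$. So the annihilator of $\Sigma$ is $H^0(\mathcal E\otimes\mathcal F\otimes L)$. This bundle is semistable of degree $abc-hb-fa=au-hb$. If the degree is not zero, $M(S;a,h,u)$ follows. If it is zero, then $H^0(\mathcal E\otimes\mathcal F\otimes L')=0$ for a general line bundle $L'$ of degree $c$. Since $L'$ is a translate of $L$, we conclude by translating all the $z_i$ simultaneously.

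Now let $j$ be arbitrary. If $\mu_{a,h,u}$ is surjective we are done. Otherwise it is injective. Let $Q$ be its cokernel and $Q_i\subset Q$ the image of $\alpha_i\otimes U$. Since $h\geq a$, the $Q_i$ span $Q$. By symmetry, $\dim\sum_{i\in I}Q_i$ depends only on $|I|$. By submodularity it is a concave function of $|I|$, so it is at least $|I|\dim Q/h$. Rado's theorem \cite[Section 11.2]{Ox11} says that, if $j$ general vectors are chosen in each $Q_i$, then their span has dimension
$$
\min_{I\subset\{1,\dots,h\}}\Big(\dim\sum_{i\in I}Q_i+j(h-|I|)\Big).
$$
This is at least $\min\{\dim Q,jh\}$, which gives $M_j(S;a,h,u)$.
\end{proof}

The next lemma trades one tangent direction at each point for a general vector.

\begin{Lemma}\label{free}
Let $Y$ be a Segre-Veronese variety, $L=\cO_Y(1)$, and $D\subset Y$ a smooth irreducible divisor such that $L-D$ is globally generated. Consider the curves $R:\P^1\to Y$ of a fixed multidegree that project isomorphically onto a line or a conic in each factor. Set $\ell=D\cdot R$ and $e=(L-D)\cdot R+1$. If
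$$
\ell\geq2\quad\text{and}\quad(h+e)e\leq h^0(Y,L-D),
$$
then $M_{j+1}(D;a,h,u)$ implies $M_j(Y;a,h,u)$.
\end{Lemma}

\begin{proof}
The quotient $V_Y/V_D=H^0(Y,L-D)^*$ is an irreducible representation of a product of general linear groups. Both $|L|$ and $|L-D|$ cut complete linear series on $R$. So $\langle R\rangle\subset V_Y$ has dimension $e+\ell$, its image in $V_Y/V_D$ has dimension $e$, and any $e$ points of $R\setminus D$ give a basis of this image. If $R_1,\dots,R_h$ are general, they are transverse to $D$, and by Lemma~\ref{stat} the images of their spans are in direct sum.

Since $\ell\geq 2$, we can parametrize a general curve so that $R(0),R(1)\in D$. The curves with this property form an irreducible family, which is a fiber bundle over an open subset of $D\times D$. So we can fix general points $p_1,\dots,p_h\in D$, and the statements above hold for general curves $R_i$ with $R_i(0)=p_i$ and $R_i(1)\in D$.

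Choose $e$ general points on each $R_i$, and complete them with points of $Y$ to a basis of a complement of $V_D$ in $V_Y$. We use these points as $N_Y-N_D$ of the $p_i$ with $i>h$, and we take the remaining $p_i$ general in $D$. Then $U$ is identified with the analogous quotient of $V_D$. We have $\T_{p_i}Y=\T_{p_i}D+\langle R_i'(0)\rangle$. Modulo $p_i$ and the $e$ points on $R_i$, the vector $R_i'(0)$ is congruent to a vector $w_i\in V_D/\langle p_i\rangle$, which depends only on $R_i$ and on these $e$ points.

We claim that the possible vectors $w_i$ span $V_D/\langle p_i\rangle$. Identify sections of $L$ on $R_i$ with polynomials of degree less than $e+\ell$. Let $t_1=0,t_2=1,t_3,\dots,t_\ell$ be the parameters of $R_i\cap D$, and let $g$ be the polynomial of degree $e$ vanishing at the chosen points. The sections vanishing at these points and at $p_i$ are the products $g\varphi$ with $\deg\varphi<\ell$ and $\varphi(0)=0$. Lagrange interpolation gives $\varphi'(0)=\sum_{k\geq2}\lambda_k\varphi(t_k)$, with non-zero $\lambda_k$ independent of $g$. Therefore
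$$
w_i=\sum_{k=2}^{\ell}\lambda_k\frac{g(0)}{g(t_k)}R_i(t_k).
$$
As a root of $g$ tends to $1$, the line spanned by $w_i$ tends to the one spanned by $R_i(1)$, a general point of $D$. This proves the claim.

By $M_{j+1}(D;a,h,u)$, some maximal minor of the matrix of generators in $A\otimes U$ is non-zero when $w_1,\dots,w_h$ are replaced by general vectors. In each $w_i$ this minor is either linear or constant. The $w_i$ vary independently in irreducible families, and by the claim each family spans. So the minor is non-zero for a general choice of the curves and of the points on them.
\end{proof}

\begin{Proposition}\label{sparse}
Let $Z$ be a Segre-Veronese variety with $14$ factors, and let $b\geq40$. If $a\leq h\leq2.7\,b$ and $u\leq2.7\,b$, then $M(\P^{b-1}\times Z;a,h,u)$ holds.
\end{Proposition}

\begin{proof}
If a factor has degree at least two, projecting from the span of the preimage of a hyperplane of that factor lowers its degree by one. By Lemma~\ref{basic}(d) we may thus assume that all degrees equal one. We now apply Lemma~\ref{free} repeatedly, each time replacing $Y=\P^{b-1}\times Z$ by $D$.
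\begin{enumerate}
\item While some factor of $Z$ has dimension at least two, let $D$ be the preimage of a hyperplane in it. We end with $Z=(\P^1)^{14}$.
\item Divide the lines into two groups of seven. While a group has more than one line, let $D$ be the preimage of the diagonal in the product of two of them. This replaces two lines by one and adds their degrees. We end with $Z=\P^1\times\P^1$ in bidegree $(7,7)$.
\item Let $D=\P^{b-1}\times C$, where $C\subset\P^1\times\P^1$ is a smooth curve of type $(2,2)$. It is embedded as an elliptic normal curve of degree $28$.
\end{enumerate}
The curves $R$ have degree one in every factor, including $\P^{b-1}$, except that in (1) they have degree two in the factor being cut. The numerical data are as follows.
\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
step & $\ell$ & $e$ & $h^0(Y,L-D)$\\
\hline
(1) & $2$ & $15$ & $\geq2^{13}\,b$\\
(2) & $2$ & $14$ & $\geq6\cdot8\,b$\\
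(3) & $4$ & $12$ & $=36\,b$\\
\hline
\end{tabular}
\end{center}
In each row $(2.7\,b+e)e\leq h^0(Y,L-D)$, since $b\geq40$. So we are reduced to $M_j(\P^{b-1}\times C;a,h,u)$ for some $j$, and this holds by Lemma~\ref{elliptic}.
\end{proof}

\begin{Proposition}\label{propM}
Let $Y$ be a Segre-Veronese variety of dimension $y$ with $r\geq70$ factors. Let $N_Y=f+u$ and $a\geq1$, and assume that
$$
u\geq y,\qquad f\geq\frac{N_Y}{2r},\qquad \frac{u}{y}\min\{a,y\}\leq\frac23f.
$$
Then $M(Y;a,h,u)$ holds for every $h\leq f$.
\end{Proposition}

\begin{proof}
It suffices to treat the case $a\leq y$ and $h\in\{\lfloor au/y\rfloor,\lceil au/y\rceil\}$. Indeed, injectivity of $\mu_{a,h,u}$ persists when $h$ decreases, and surjectivity persists when $h$ increases. If $a>y$, write $a=ly+a'$ with $1\leq a'\leq y$. Then $\mu_{y,u,u}$ is bijective, and Lemma~\ref{basic}(b) gives injectivity for $h\leq lu+\lfloor a'u/y\rfloor$ and surjectivity for $h\geq lu+\lceil a'u/y\rceil$.

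Write $u=qy+u_0$ with $y\leq u_0<2y$, and $h=aq+h_0$. Then $a\leq h_0\leq2a$ and $aq\leq\frac23f$. Let $Y=Y_0\times Y_1$ and $V_0$ be as in Lemma~\ref{crude}, with $o$ a coordinate point, and set $b=\dim Y_1+1$. By \eqref{light}, $b>40$ and $y\leq1.35\,b$, so $h_0,u_0\leq2.7\,b$. By \eqref{size}, $N_{Y_1}\geq6rb$, and hence $\dim V_0\leq N_Y/(6r)\leq f/3$. Set $f_0=\dim V_0-u_0$. We divide the $f$ points into two sets.

The first set consists of $f_0$ general points, $h_0$ of which carry a general $\alpha_i$. Let $\Sigma_0$ be their contribution to \eqref{Sigma}. Grade the monomial basis of $V_Y$ by the degree in the affine coordinates of $Y_1$ centered at $o$. Then $V_0$ is the part of degree at most one, and the graded projection $V_Y\to V_0$ maps $Y$ birationally onto $Y_0\times\P^{b-1}$. By Proposition~\ref{sparse}, the projection of $\Sigma_0$ to $A\otimes V_0$ has dimension $af_0+\min\{h_0y,au_0\}$. Let $\gamma(t)$ be the automorphism of $Y$ acting by $t^k$ in degree $k$. The limit of $\gamma(t)\Sigma_0$ as $t\to0$ is spanned by the lowest degree terms of the elements of $\Sigma_0$. So it meets $A\otimes V_0$ in a subspace of the same dimension $af_0+\min\{h_0y,au_0\}$.

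The second set consists of $f-f_0\geq\frac23f\geq aq$ general points. For each basis vector $e_k$ of $A$, we give $q$ of them the vector $\alpha_i=e_k$. Their contribution $\Sigma_1$ is a direct sum of spaces $e_k\otimes E_k$, where $E_k$ is spanned by $q$ general tangent spaces and $f-f_0-q$ general points. We have
$$
N_Y-q(y+1)\geq f-q\geq\frac f3\geq\frac{N_Y}{6r},\qquad q(y+1)+(f-f_0-q)=N_Y-\dim V_0.
$$
By Lemma~\ref{crude}, each $E_k$ is a complement of $V_0$. So $\Sigma_1$ is a complement of $A\otimes V_0$, and for general $t$
$$
\dim(\gamma(t)\Sigma_0+\Sigma_1)\geq af_0+\min\{h_0y,au_0\}+a(qy+f-f_0)=af+\min\{hy,au\}.\qedhere
$$
\end{proof}

\section{Secant defectivity of Segre-Veronese varieties}\label{mainsec}

In this section we deduce Theorem~\ref{main_intro}. We first show that Proposition~\ref{propM} also controls a large factor of degree two.

\begin{Lemma}\label{quadratic}
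Let $Z$ be a Segre-Veronese variety of dimension $z$ with at least $70$ factors, and let $m\geq2z$. Then $V^m_2\times Z$ is $\lfloor N_Z(m-z)/2\rfloor$-independent.
\end{Lemma}

\begin{proof}
Set $X=V^m_2\times Z$ and $f=\lfloor N_Z(m-z)/2\rfloor$. If $m\in\{2z,2z+1\}$, then
$$
N_X-f(m+z+1)\geq\frac{N_Z}2(2m+2+z^2+z)\geq(m+z+1)^2,
$$
and Lemma~\ref{stat} applies. Let $m\geq2z+2$, and assume the statement for $m-2$.

Write $\C^{m+1}=A\oplus B$ with $\dim A=2$, and let $Y=\P(B)\times Z$, of dimension $y=m-2+z$. Then $u=N_Y-f=\lceil N_Zy/2\rceil$, $f\geq N_Y/4$ and $2u/y\leq N_Z+1\leq\frac23f$. By Proposition~\ref{propM}, the map $\mu_{2,N_Z,u}$ is injective. With $p_i=(\beta_i,z_i)$, consider the points of $X$ given by
$$
x_i=(\alpha_i+\beta_i)^2\otimes z_i\ \text{ for } i\leq N_Z,\qquad x_i=\beta_i^2\otimes z_i\ \text{ for } N_Z<i\leq f.
$$
Let $\pi$ be the projection of $V_X=(\Sym^2A\oplus(A\otimes B)\oplus\Sym^2B)\otimes V_Z$ onto the middle summand. For $i\leq N_Z$ it maps $\T_{x_i}X$ onto $\T_{(\alpha_i,p_i)}(\P(A)\times Y)$, with kernel spanned by $(\alpha_i^2-\beta_i^2)\otimes z_i$. For $i>N_Z$ it maps $\T_{x_i}X$ onto $A\otimes p_i$, with kernel $\T_{x_i}(V^{m-2}_2\times Z)$.

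Suppose that $\sum v_i=0$, with $v_i\in\T_{x_i}X$. By Lemma~\ref{basic}(a), $\pi(v_i)=0$ for every $i$. The vectors $\alpha_i^2\otimes z_i$, $i\leq N_Z$, are linearly independent, so $v_i=0$ for $i\leq N_Z$. There remain $f-N_Z=\lfloor N_Z(m-2-z)/2\rfloor$ vectors, which vanish by induction.
\end{proof}

\begin{Proposition}\label{almost}
Let $X$ be a Segre-Veronese variety of dimension $n$ with $r\geq72$ factors. Assume that $d_r\geq2$ or $n_r+1\leq2(n-n_r)$. Then $X$ is $h$-independent for
$$
h\leq\frac{N_X}{n+\frac{13}4}.
$$
\end{Proposition}

\begin{proof}
Set $N=N_X$. The assumption on the last factor and \eqref{size} give
\begin{equation}\label{twolargest}
N_{F_{r-1}}N_{F_r}\geq\frac{(n+1)^2}{3r^2},
\end{equation}
and so $N\geq2(n+1)^2$. As $n\geq17$, the assumption on $h$ gives
\begin{equation}\label{slack}
h\leq\frac N{n+1}-\frac{2N}{(n+1)^2}\leq\frac N{n+1}-4.
\end{equation}

Suppose first that $d_r=1$. Write $X=\P^{a-1}\times Y$, with $a=n_r+1\leq2y$, where $y=\dim Y$. Let $f=\lceil N/(n+1)\rceil$ and $u=N_Y-f=\lfloor yN_Y/(a+y)\rfloor$. Then
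$$
u\geq y,\qquad f\geq\frac{N_Y}r,\qquad\frac N{n+1}-2\leq\frac{au}y\leq f.
$$
Write $a=a_1+a_2$ with $a_1,a_2\leq\frac23a$, and set $h_i=\lfloor a_iu/y\rfloor$. By Proposition~\ref{propM} both maps $\mu_{a_i,h_i,u}$ are injective. By Lemma~\ref{basic}(a) and (b), $X$ is $(h_1+h_2)$-independent, and $h_1+h_2\geq h$ by \eqref{slack}.

Now suppose that $d_r\geq2$. If $N\geq(n+1)^3$, then \eqref{slack} allows us to apply Lemma~\ref{stat}. By \eqref{size} this covers $d_r\geq3$. So let $X=V_2^m\times Z$, with $m=n_r$, and $N<(n+1)^3$. Then $N_Z<2r^3(m+1)$. Set $c=n_{r-1}+1$ and $z=\dim Z\leq r(c-1)$. If $d_{r-1}\geq2$, then $N_Z\geq2^{r-3}c^2$, so $m\geq8r^2c^2$, and we put $j=0$. If $d_{r-1}=1$, then $N_Z\geq2^{r-2}c$, so $m\geq8r^2c$, and we put $j=c-2$. In both cases $m\geq2z$ and $(j+1)m\geq8z^2$. Hence
$$
\Big(m+z+\frac{13}4\Big)(m-z+j)-(m+1)(m+2)=\Big(j+\frac14\Big)m-(z-j)\Big(z+\frac{13}4\Big)-2\geq0,
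$$
and therefore $h\leq N_Z(m-z+j)/2$. If $d_{r-1}\geq2$, we conclude by Lemma~\ref{quadratic}.

If $d_{r-1}=1$, write $Z=\P^{c-1}\times Z'$, $z'=\dim Z'$, $X'=V^m_2\times Z'$ and $q=\lceil h/c\rceil$. Since $m-z+j=m-z'-1$, we get $q\leq N_{Z'}(m-z')/2$. So $X'$ is $q$-independent by Lemma~\ref{quadratic}. From \eqref{slack} and $2N_{X'}\geq(n+1)^2$ we get $q(\dim X'+c)=q(n+1)\leq N_{X'}$. We conclude by Lemma~\ref{basic}(c).
\end{proof}

We can now prove the main result, which we restate in the present notation.

\begin{Theorem}\label{main}
Let $X=Y\times F_r$ be a Segre-Veronese variety with $r\geq80$ factors, $y=\dim Y$ and $a=n_r+1$. Then $X$ is $h$-defective if and only if $d_r=1$ and $N_Y-y<h<\min\{a,N_Y\}$. In this case $\dim\sec_h(X)=h(a+N_Y-h)-1$.
\end{Theorem}

\begin{proof}
Assume first that $d_r=1$ and $a\geq\frac85y$. For $\frac35N_Y\leq h\leq N_Y-y$, Proposition~\ref{propM} applies with $f=h$, so $X$ is not $h$-defective. This range contains $h_*=\lceil\frac35N_Y\rceil$, and $h_*\leq\frac8{13}N_Y\leq N_X/(a+y)$. So $X$ is $h_*$-independent, which settles all smaller $h$.

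If $N_Y-y<h\leq N_Y$, then each $\T_{p_i}Y$ surjects onto $U=V_Y/\langle p_1,\dots,p_h\rangle$, because the other $h-1$ points are general. So the image of $\mu_{a,h,N_Y-h}$ is $\langle\alpha_1,\dots,\alpha_h\rangle\otimes U$. It follows that $\sec_h(X)$ is the whole space for $h\geq\min\{a,N_Y\}$. For $N_Y-y<h<\min\{a,N_Y\}$, its affine cone has dimension $h(a+N_Y-h)$, which is smaller than both $h(a+y)$ and $aN_Y$.

Assume now that $d_r\geq2$ or $a<\frac85y$. Since $N_Y\geq3y$, we have to show that $X$ is never defective. Write $X=X_0\times X_1$, where $X_0$ is a light part with $8$ factors, and let $n=\dim X$. By \eqref{light}, $\dim X_1\geq5\dim X_0$. Comparing $X_0$ with $F_{r-39},\dots,F_{r-1}$, we also get $\dim X_0\leq y/5$. So if $d_r=1$, then $a\leq2(y-\dim X_0)$. In every case Proposition~\ref{almost} applies to $X_1$. Inequality \eqref{twolargest} holds for $X$, and using \eqref{light} for $24$ factors of $X_1$ we obtain
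$$
N_{X_1}\geq2^{r-34}N_{X_0}^3\frac{(n+1)^2}{3r^2}\geq200\,N_{X_0}^3(n+1)^2.
$$
These are the hypotheses of Proposition~\ref{exact} below, by which $X$ is not $h$-defective for any $h$.
\end{proof}

Recall that $X$ is \textit{$h$-identifiable} if a general point of $\sec_h(X)$ lies in the span of a unique set of $h$ points of $X$.

\begin{Corollary}
Let the notation be as in Theorem~\ref{main}, and let $n=\dim X$. If $d_r=1$ and $a\geq N_Y-y+2$, then a general tensor in $V_X$ has rank $\min\{a,N_Y\}$. Otherwise it has rank $\lceil N_X/(n+1)\rceil$, and $X$ is $h$-identifiable whenever $(h+1)(n+1)\leq N_X$.
\end{Corollary}

\begin{proof}
The ranks are read off from Theorem~\ref{main}. By \cite[Theorem 1.5]{MM24}, a variety with generically finite Gauss map is $h$-identifiable if it is not $(h+1)$-defective and $(h+1)(n+1)\leq N_X$. The Gauss map of $X$ is finite, as $X$ is smooth and not linear.
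\end{proof}

\begin{Remark}
We have not optimized the constant $80$, but it cannot be lowered to $4$. Abo and Brambilla \cite{AB12} found infinitely many defective Segre-Veronese varieties with three or four factors that are not unbalanced. Their total degrees are unbounded, so the assumption on $r$ cannot be replaced by a lower bound on $d_1+\dots+d_r$ either.
\end{Remark}

\section{Toric degenerations of Segre-Veronese varieties}\label{toric}

It remains to prove Proposition~\ref{exact}, which passes from an almost optimal bound for $X_1$ to the optimal one for $X_0\times X_1$.

\begin{Notation}
Let $X=X_0\times X_1$, where $X_0=V^{m_1}_{\delta_1}\times\dots\times V^{m_k}_{\delta_k}$ with $k\geq2$. Set $m=\dim X_0$, $\nu=\dim X_1$, $n=m+\nu$ and $K=N_{X_0}$. The monomial basis $(e_p)$ of $V_{X_0}$ is indexed by
$$
P=\big\{p=(p^1,\dots,p^k)\ \big|\ p^l\in\N^{m_l+1},\ |p^l|=\delta_l\big\}.
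$$
Let $\varepsilon_i$ denote the unit vectors. Two points of $P$ are \textit{adjacent} if they differ in a single component, by some $\varepsilon_j-\varepsilon_i$. This makes $P$ a connected graph. A \textit{cell} is a subset
$$
\prod_{l=1}^k\{o^l+\varepsilon_0,\dots,o^l+\varepsilon_{m_l}\}\subset P,\qquad o^l\in\N^{m_l+1},\quad|o^l|=\delta_l-1.
$$
A point $p$ of a cell and its $m$ neighbors in that cell form an affine basis of the affine span of $P$, which we call a \textit{star} at $p$. We fix the function $w(p)=\|p\|^2+\eta(p)$, where $\|\cdot\|$ is the Euclidean norm and $\eta:P\to\R$ is general and sufficiently small.
\end{Notation}

\begin{Definition}
Let $\psi$ be an affine function such that $c=w+\psi$ is injective on $P$. List the points of $P$ by increasing value of $c$, and discard each point lying in the affine span of the earlier ones. This leaves an affine basis $\sigma$, with first point $p$. We call $(p,\sigma)$ a \textit{type} with \textit{center} $p$. Its \textit{load} is the vector $\nu\mathbf 1_{\{p\}}+\mathbf 1_\sigma\in\Z^P$, whose entries add up to $n+1$.
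\end{Definition}

\begin{Lemma}\label{limit}
Suppose given $h$ types, not necessarily distinct, $h_p$ of which have center $p$. Assume that $X_1$ is $h_p$-independent for every $p$, and that the entries of the total load are all at most $N_{X_1}$, or all at least $N_{X_1}$. Then $X$ is not $h$-defective.
\end{Lemma}

\begin{proof}
To a type $(p,\sigma)$ defined by $\psi$ we associate the point $(\xi_t,x)\in X$, where $\xi_t=\sum t^{\psi(p')}e_{p'}$, $t>0$, and $x\in X_1$ is general. Apply the linear automorphism $e_{p'}\mapsto t^{w(p')}e_{p'}$, which is the same for all types. It takes $\T_{\xi_t}X_0$ to the space of vectors $\sum\varphi(p')t^{c(p')}e_{p'}$ with $\varphi$ affine. The non-zero Pl\"ucker coordinates of this space correspond to the affine bases in $P$, and $\sigma$ is the only such basis that minimizes the sum of the values of $c$. So, as $t\to0$, the image of $\T_{(\xi_t,x)}X$ tends to
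$$
e_p\otimes\T_xX_1\oplus\bigoplus_{p'\in\sigma\setminus\{p\}}\langle e_{p'}\otimes x\rangle.
$$
The sum of the $h$ limits splits along the summands $e_p\otimes V_{X_1}$. Each summand contains $h_p$ general tangent spaces and some further general points. Their dimensions add up to the total load at $p$, and by assumption they span a space of dimension equal to the minimum of this load and $N_{X_1}$. The lemma follows by semicontinuity.
\end{proof}

\begin{Lemma}\label{types}
Every star at $p$ is a type with center $p$. If $p',p''\in P$ are adjacent, there are two types whose loads differ by $\mathbf 1_{\{p'\}}-\mathbf 1_{\{p''\}}$.
\end{Lemma}

\begin{proof}
Fix a cell, defined by $o=(o^l)$, and a point $p$ in it. The function $x\mapsto\|x-o\|^2-k$ vanishes on the cell, takes positive integer values on the rest of $P$, and differs from $\|x\|^2$ by an affine function. We can choose $\psi$ so that $c(p)=0$ and $c$ takes any prescribed values at the $m$ neighbors of $p$ in the cell. On the cell, $c-\eta$ is then affine. If the prescribed values are small, then $c>1/2$ outside the cell. Fix $\theta$ with $\max|\eta|\ll\theta\ll1$. Prescribing general values close to $\theta$, we obtain the star.

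Now let $p',p''$ be adjacent. As $k\geq2$, some cell contains a square with consecutive vertices $p,\tilde p,p'',p'$, whose two directions belong to different factors. Set $\beta=\eta(\tilde p)+\eta(p')-\eta(p)-\eta(p'')$. Exchanging $(p,p')$ with $(\tilde p,p'')$ if necessary, we have $\beta>0$. Prescribe $c(\tilde p)=\beta$, $c(p')=2\beta$, and general values close to $\theta$ at the other neighbors of $p$. Then $c(p'')=2\beta$, and $c$ takes its four smallest values on the square.

The equality $c(p')=c(p'')$ is the only coincidence among the values of $c$. Indeed, if $x-x'$ is not parallel to the square, then $c(x)-c(x')$ depends on the general prescribed values. If it is parallel to the square, and $x\neq x'$ is not a vertex of the square, then $c(x)-c(x')$ is a non-constant affine function of $\eta(x)$. So raising or lowering $c(\tilde p)$ slightly gives two orderings of $P$ that differ only by the exchange of $p'$ and $p''$, in third and fourth position. Since $\{p,\tilde p,p'\}$ and $\{p,\tilde p,p''\}$ have the same affine span, the two types differ only in that one contains $p'$ and the other contains $p''$.
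\end{proof}

\begin{Proposition}\label{exact}
Assume that $m\geq8$, $\nu\geq5m$ and $N_{X_1}\geq200K^3(n+1)^2$, and that $X_1$ is $q$-independent for all $q\leq N_{X_1}/(\nu+\frac{13}4)$. Then $X=X_0\times X_1$ is not $h$-defective for any $h$.
\end{Proposition}

\begin{proof}
It is enough to consider $h=\lfloor N_X/(n+1)\rfloor$ and $h=\lceil N_X/(n+1)\rceil$. Let $\tau\in\Z^P$ have all entries equal to $N_{X_1}$, except one entry equal to $N_{X_1}+h(n+1)-N_X$. We construct a collection of types with total load $\tau$. It will then have exactly $h$ members.

Choose a spanning tree of the graph $P$, and set $T=K^2(n+1)$. For each edge of the tree, take $T$ copies of each of the two types given by Lemma~\ref{types}. Call these types the reserve, and let $\tau'$ be $\tau$ minus the load of the reserve. Then
$$
|\tau'_p-N_{X_1}|\leq2(K-1)T(n+1)+n\leq N_{X_1}/100\qquad\text{for every }p\in P.
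$$

We first realize $\tau'$ by stars with real multiplicities. Distribute a mass $x_p$ equally among the cells containing $p$, and take the corresponding stars at $p$ with these multiplicities. The total load is $(\nu+1)x+Sx$, for the following matrix $S$. If $p'$ is adjacent to $p$ in the $l$-th component, then $S_{p',p}$ is the inverse of the number of non-zero entries of $p^l$. All other entries of $S$ vanish. If $p'^{\,l}$ has $s$ non-zero entries, then $p'$ has $sm_l$ neighbors $p$ in the $l$-th component, and each such $p^l$ has between $s/2$ and $2s$ non-zero entries. So every row sum of $S$ lies between $m/2$ and $2m$.

Set $\bar x=N_{X_1}/(\nu+1)$. As $2m/(\nu+1)<0.4$, the map $x\mapsto(\tau'-Sx)/(\nu+1)$ is a contraction of the box $[0.58\,\bar x,1.01\,\bar x]^P$ into itself. Its fixed point $x$ realizes $\tau'$. Adding up all the entries, we see that $\sum x_p=h-2(K-1)T$ is an integer.

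There are at most $K^2$ stars. Round each multiplicity up or down to an integer, keeping the sum unchanged. The load of these stars and of the reserve now differs from $\tau$ by an integer vector whose entries add up to zero, and whose $\ell^1$-norm is at most $T$. Such a vector is an integer combination of the vectors $\mathbf 1_{\{p'\}}-\mathbf 1_{\{p''\}}$ attached to the edges of the tree, with coefficients of absolute value at most $T$. So, replacing for each edge some copies of one of its two reserve types by the other, we make the total load equal to $\tau$.

Finally we bound the number $h_p$ of types with center $p$. The stars containing $p$ and not centered at $p$ number at least $(Sx)_p-K^2\geq2.32\,\bar x-K^2$, since $m\geq8$. Hence
$$
(\nu+1)h_p\leq N_{X_1}+n+K^2-2.32\,\bar x\leq N_{X_1}-\frac94\,\bar x.
$$
This gives $h_p\leq N_{X_1}/(\nu+\frac{13}4)$. So $X_1$ is $h_p$-independent, and Lemma~\ref{limit} applies.
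\end{proof}

\end{document}
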